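# Stability Thresholds of Kähler-Einstein Fano Varieties Are Not Constructible

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that in every sufficiently large dimension $n$ there is a one-parameter family of Kähler-Einstein Fano varieties on which the stability threshold $\delta$ takes infinitely many values. All of them are less than $1+c_0/n$, for an absolute constant $c_0$. On the very general member $\delta$ is transcendental. Thus the range $\delta<1+1/n$, in which $\delta$ is known to be rational and constructible, is optimal up to the constant.

## Introduction

In the last ten years the search for Kähler-Einstein metrics on a Fano variety $X$ has come to center on one real number, the stability threshold $\delta(X)$ of Fujita-Odaka [FO] and Blum-Jonsson [BJ]. The variety is K-stable exactly when $\delta(X)>1$ [LXZ], and it then carries a (singular) Kähler-Einstein metric [Li]; see [XZ] for a recent survey.

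The moduli theory of Fano varieties rests on the behavior of $\delta$ in families. Blum and Liu [BL] proved that $\delta$ is lower semicontinuous in the Zariski topology. Blum, Liu and Xu [BLX] proved that $\min\{\delta,1\}$ is constructible, so that it takes finitely many values on a family. Liu, Xu and Zhuang [LXZ] raised the cut-off to $1+1/n$, where $n=\dim X$, and showed that below this value $\delta$ is rational. Above it, $\delta$ is still computed by a quasi-monomial valuation (see [KL]), but to our knowledge it has remained open whether $\delta$ itself is constructible. We show that it is not, and that the failure begins at a distance of order $1/n$ from $1$.

**Theorem A:** *There is a constant $c_0$ with the following property. For every sufficiently large $n$ there are a $\mathbb Q$-Gorenstein family $\{X_p\}_{p\in B}$ of $n$-dimensional klt Fano varieties over a smooth irreducible curve, and a transcendental number $\delta_\infty$, such that:*

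1. *$1<\delta(X_p)\le\delta_\infty<1+c_0/n$ for all $p\in B$. In particular, every $X_p$ is K-stable and Kähler-Einstein.*
2. *$\delta(X_p)=\delta_\infty$ for all but countably many $p$.*
3. *$\delta(X_p)<\delta_\infty$ on a subset of $B$ that is dense in the classical topology.*
4. *$\delta(X_p)$ takes infinitely many values on every non-empty classical open subset of $B$.*

It follows that no dimension-independent cut-off larger than $1$ is possible in the theorem of [BLX] on $\delta$. The proof also shows that $\delta$ violates the ascending chain condition on K-stable Fano varieties of fixed dimension and volume.

The method comes from the work of Boyer, Galicki and Nakamaye [BGN] on the surface of degree $16$ in $\mathbb P(1,3,5,8)$, which builds on [DK, JK]. They bound the multiplicity of an anticanonical divisor in a local chart by its weighted degree, and they treat the worst points by blowing up and applying inversion of adjunction. We apply these two steps to a family of Brieskorn hypersurfaces over a Fano variety $Y$. The multiplicity bound is then so strong that it determines $\delta$ of the total space exactly, in terms of the expected vanishing order of a prescribed divisor over $Y$ (Theorem 2.1). Related formulas are known for cones and projective bundles [ZZ] and for generalized Eckardt points [AZ].

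It remains to find a divisor whose expected vanishing order varies badly. Here we adapt two known ideas. The first is that nefness of an irrational class on a ten-point blow-up of the plane can fail on a countable dense set of configurations, as in Lesieutre's example [Le]. The second is the use of toric bundles to produce irrational and transcendental volumes, due to Cutkosky [Cu] and to Küronya, Lozovanu and Maclean [KLM]. Quadratic irrational values of the *local* threshold at points of a cubic surface appear in [AZ].

Our varieties are singular, and we have not computed $c_0$. This leaves the following questions.

**Problem B:** *Is $\delta$ constructible in families of smooth Fano varieties? Can $c_0$ be taken arbitrarily close to $1$?*

## 1. Hypersurfaces in Weighted Cones over Fano Varieties

We work over $\mathbb C$. A Fano variety is a projective klt variety with ample anticanonical class. A divisorial valuation is a positive rational multiple of the order of vanishing along a prime divisor over $X$, and $A_X(w)$ denotes its log discrepancy.

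A valuation $w$ filters $H^0(X,-kK_X)$. Let $S_X(w)$ be the limit, for $k$ large and divisible, of the mean of $w(\varphi)/k$ over a basis adapted to this filtration. By [BJ],
$$S_X(w)=\frac1{(-K_X)^n}\int_0^\infty \operatorname{vol}(-K_X-tw)\,dt,\qquad \delta(X)=\inf_w\frac{A_X(w)}{S_X(w)}>0,\tag{1.1}$$
where the infimum is over divisorial valuations. We set $A=S=0$ for the trivial valuation. Comparing filtrations gives, for $a\ge0$,
$$w(\varphi)\le a\,w'(\varphi)+bk\ \text{ for all } 0\neq\varphi\in H^0(X,-kK_X)\quad\Longrightarrow\quad S_X(w)\le aS_X(w')+b.\tag{1.2}$$

We use three standard facts. Here $Z$ is smooth, $D$ is an effective $\mathbb Q$-divisor on $Z$, and lc means log canonical.

- (a) If $D$ has multiplicity at most $1$ everywhere, then $(Z,D)$ is lc [La, 9.5.13].
- (b) If $G\not\subset\operatorname{Supp}D$ is a smooth prime divisor and $(G,D|_G)$ is lc, then $(Z,G+D)$ is lc near $G$ [KM, 5.50].
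- (c) Let $Z\to X$ be dominant and generically finite. Suppose that a generator of $K_X$ pulls back to $h$ times a generator of $K_Z$. Then $A_X(w)=A_Z(w)+w(h)$ for divisorial valuations $w$ with a center on $Z$ (cf. [KM, 5.20]).

Let $Y$ be a Fano variety of dimension $m\geq2$, and put
$$R=\bigoplus_{j\ge0}H^0(Y,-jK_Y),\qquad \hat Y=\operatorname{Spec}R.$$
Over the smooth locus of $Y$, the punctured cone is the canonical bundle minus its zero section. Hence $K_{\hat Y}$ is generated by a form $\omega$ of weight $1$, given locally by $dt\wedge dy_1\wedge\dots\wedge dy_m$. A $\mathbb C^*$-invariant divisorial valuation $\hat u$ with a center on $\hat Y$ has the form
$$\hat u(h)=u(h)+\sigma j\quad(h\in R_j),\qquad\text{and}\qquad A_{\hat Y}(\hat u)=A_Y(u)+\sigma.\tag{1.3}$$
Here $u$ is a divisorial or trivial valuation on $Y$, and $\sigma\ge0$ is rational. The center of $\hat u$ is the vertex exactly when $\sigma>0$.

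Fix an integer $N\ge3$ and a positive multiple $J$ of the Cartier index of $K_Y$. Consider the Brieskorn polynomial
$$g(z)=\sum_{i=1}^{N+1}z_i^{a_i}=z_1^N+\dots+z_{N-1}^N+z_N^{2N-1}+z_{N+1}^{2N+1}.$$
Put $d=JN(4N^2-1)$ and give $z_i$ the weight $q_i=d/a_i$. Every $q_i$ is divisible by $J$, and
$$\sum q_i-d=J,\qquad \gamma:=\frac{\max a_i}{\min q_i}=\frac{2N+1}{JN(2N-1)}\le\frac2{JN}.\tag{1.4}$$
For non-zero $f\in R_d$ define
$$\mathcal R=R[z]/(g-f),\qquad \hat X=\operatorname{Spec}\mathcal R,\qquad X=\operatorname{Proj}\mathcal R,\qquad I=J+1.$$
The ring $\mathcal R$ is a free $R$-module with basis the monomials $z^\beta$ with $\beta_1<N$. We call these monomials *reduced*, and write $|\beta|=\sum q_i\beta_i$.

**Lemma 1.5:** *The variety $X$ is normal of dimension $m+N$. The divisor $-K_X$ is $\mathbb Q$-Cartier and ample, and $H^0(X,-kK_X)=\mathcal R_{kI}$.*

**Proof:** The map $\hat X\to\hat Y$ is flat with irreducible fibers $\{g=c\}$. It is smooth outside $\{z=0\}$, which has codimension at least two. Since $\mathcal R$ is finite and free over $R[z_2,\dots,z_{N+1}]$, it satisfies Serre's condition $S_2$. So $\hat X$ is normal. By flatness, $\mathbb C^*$ acts freely on $\hat X$ outside codimension two, as it does on $\hat Y$. Finally, $K_{\hat X}$ is generated by
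$$\Omega=\omega\wedge dz_2\wedge\dots\wedge dz_{N+1}\big/(\partial g/\partial z_1),$$
which has weight $1+\sum q_i-d=I$. Hence $\mathcal O_X(-K_X)=\mathcal O_X(I)$. ∎

As in (1.3), a divisorial valuation on $X$ extends uniquely to an invariant one on $\hat X$ whose center is not the vertex. The two have the same log discrepancy, and we identify them.

We shall choose $f$ subject to the following.

**Conditions 1.6:**

I. There is a projective birational morphism $\pi:W\to Y$ whose exceptional locus is a $\mathbb Q$-Cartier prime divisor $E$, and $(W,E)$ is purely log terminal (plt).

II. For some rational $\mu>0$ we have $\pi^*\{f=0\}=d\mu E+M$, where $M\geq0$ and $(W,E+M)$ is lc.

If $d(-\pi^*K_Y-\mu E)$ is Cartier and base point free, then a general member $M$ of its linear system satisfies II, by Bertini's theorem.

## 2. The Stability Threshold of the Hypersurface

Assume Conditions 1.6, and write $A=A_Y(E)$ and $S=S_Y(E)$. This section is devoted to the following formula.

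**Theorem 2.1:** *There is a number $N_0$, depending only on $Y$, $A$, $\mu$ and the constant $\Lambda$ of Lemma 2.2 below, such that for $N\ge N_0J$ the variety $X$ is Fano and*
$$\delta(X)=\frac{A+J\mu}{(J+1)\big(\theta S+(1-\theta)\mu\big)},\qquad\text{where }\ \theta=\frac{m+1}{m+N+1}.$$

We begin with two multiplicity estimates, one on the base and one on the fibers.

**Lemma 2.2:** *There is a constant $\Lambda$ such that every divisorial valuation $u$ on $Y$ satisfies*
$$S_Y(u)\le S\cdot u(E)+\Lambda\,A_{W,E}(u).$$

**Proof:** Take a log resolution $\widetilde W$ of $(W,E)$, and write the pull-back of $K_W+E$ as $K_{\widetilde W}+\widetilde E+\Gamma$. Since $(W,E)$ is plt, the coefficients of $\Gamma$ are at most $1-\eta$ for some $0<\eta\le1$. Fix a very ample divisor $\mathcal H$ on $\widetilde W$.

Let $D\sim_{\mathbb Q}-K_Y$ be effective. Write its pull-back as $a\widetilde E+D'$, with $a=\operatorname{ord}_ED$. Intersecting with $\mathcal H^{m-1}$ bounds $a$ and all multiplicities of $D'$, independently of $D$. The degree $D'\cdot\widetilde E\cdot\mathcal H^{m-2}$ is an affine function of $a$, so it is bounded too. It in turn bounds the multiplicities of $D'|_{\widetilde E}$. Let $\Lambda'$ be a common bound.

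By (a) and (b), the pair $(\widetilde W,\widetilde E+D'/\Lambda')$ is lc. So is $(\widetilde W,\widetilde E+\Gamma_{\rm red})$. A convex combination of the two shows that $(\widetilde W,\widetilde E+\Gamma+\eta D'/\Lambda')$ is lc. Since $u(\widetilde E)\le u(E)$, we obtain
$$u(D)\le \operatorname{ord}_E(D)\,u(E)+(\Lambda'/\eta)A_{W,E}(u).$$
Now apply (1.2). ∎

The constant $\Lambda$ depends only on $\eta$ and on intersection numbers. It can therefore be chosen uniformly in a family with a simultaneous log resolution.

**Lemma 2.3:** *Let $c\in\mathbb C$, and let $\varphi(z)$ be a polynomial of weighted degree at most $k$ that does not vanish identically on $V=\{g=c\}$. Then $\operatorname{mult}_P(\varphi|_V)\le k\gamma$ at every point $P\ne0$ of $V$.*

**Proof:** We use a coordinate projection, as in [JK, BGK]. Choose $i$ with $z_i(P)\neq0$. The remaining variables are local coordinates on $V$ at $P$. Multiply together the $a_i$ polynomials obtained from $\varphi$ by the substitutions $z_i\mapsto\epsilon z_i$ with $\epsilon^{a_i}=1$. Then eliminate $z_i^{a_i}$ using the equation of $V$.

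The result is a polynomial in the remaining variables. It is non-zero because $V$ is irreducible, and it is divisible by $\varphi$ on $V$. Its weighted degree is at most $a_ik$. So its ordinary degree, and hence its multiplicity at $P$, is at most $k\gamma$. ∎

Next we compare an arbitrary valuation with an explicit one. Call $(u,\sigma,\tau)$ *admissible* if $u$ is a divisorial or trivial valuation on $Y$ and $\sigma,\tau\ge0$ are rational numbers with
$$\sigma\tau=0,\qquad \tau d\le u(f).$$
Let $\hat u$ be given by (1.3). For an expansion in reduced monomials, define
$$w_0\Big(\sum h_\beta z^\beta\Big)=\min_\beta\big(\hat u(h_\beta)+\tau|\beta|\big),\qquad A_0=A_Y(u)+\sigma+J\tau.$$

**Lemma 2.4:** *(i) If $u$ is non-trivial, then $w_0$ is a divisorial valuation on $X$ with log discrepancy $A_0$.*

*(ii) For every divisorial valuation $w$ on $X$ there is an admissible triple such that $A_X(w)\ge A_0$ and*
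$$w(\varphi)\le w_0(\varphi)+k\gamma\,\big(A_X(w)-A_0\big)\qquad\text{for all }0\ne\varphi\in\mathcal R_k.$$
*Moreover, $X$ is klt.*

**Proof:** Start with an admissible triple for which $\hat u$ is non-trivial. All the assertions are homogeneous, so we may rescale the valuations. Adjoin to $\mathbb C(\hat Y)$ a suitable root of a uniformizer of $\hat u$. After rescaling, $\tau$ is an integer and we have:

- a smooth affine variety $U$, dominant and generically finite over $\hat Y$;
- a smooth prime divisor $F=\{\varpi=0\}\subset U$ such that $\operatorname{ord}_F$ is the unique extension of $\hat u$.

We shrink $U$ around the generic point of $F$ whenever necessary. Then $\varpi^{-\tau d}f$ is regular on $U$. By (1.3) and (c), the form $\omega$ is $\varpi^{A_Y(u)+\sigma-1}$ times a generator of $K_U$. Put
$$Z=\{(y,\zeta)\in U\times(\mathbb C^{N+1}\setminus0)\ :\ g(\zeta)=\varpi^{-\tau d}f(y)\},\qquad G=Z\cap\{\varpi=0\}.$$
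The variety $Z$ is smooth over $U$ with irreducible fibers. So $G$ is a smooth prime divisor.

The equations $z_i=\varpi^{\tau q_i}\zeta_i$ define a dominant, generically finite map $Z\to\hat X$. By (1.4),
$$\Omega\ \text{ pulls back to }\ \varpi^{A_0-1}\ \text{ times a generator of }K_Z.\tag{2.5}$$
A non-zero element $\varphi\in\mathcal R$ pulls back to $\varpi^{w_0(\varphi)}\varphi'$. Here $\varphi'$ is a combination of reduced monomials in $\zeta$, whose coefficients are regular on $U$ and do not all vanish on $F$. Reduced monomials are linearly independent on every hypersurface $\{g=c\}$. So, after shrinking $U$, the function $\varphi'$ does not vanish identically on any fiber of $G\to F$.

In particular, $\operatorname{ord}_G$ restricts to $w_0$. This valuation is invariant, and its center is not the vertex because $\sigma\tau=0$. Together with (2.5) and (c), this proves (i).

For (ii), restrict $w$ to $\mathbb C(\hat Y)$. The restriction $\hat u$ is invariant, and it is divisorial or trivial. This defines $u$ and $\sigma$. Put $\tau=\min_i w(z_i)/q_i$. The center of $w$ is not the vertex, so $\sigma\tau=0$. Since $\hat u(f)=w(g)\ge\tau d$, the triple is admissible.

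Suppose first that $\hat u$ is non-trivial. Extend $w$ to $\mathbb C(Z)$. The extension restricts to $\operatorname{ord}_F$ on $U$, and $\min_iw(\zeta_i)=0$. So it has a center on $Z$, which lies in $G$ and dominates $F$, and $w(\varpi)=1$. By (2.5) and (c),
$$A_X(w)=A_0+A_{Z,G}(w)\ge A_0>0.$$
If $\varphi\in\mathcal R_k$, then $\varphi'$ has weighted degree at most $k$ in $\zeta$. By Lemma 2.3, its multiplicities on the fibers of $G\to F$, and hence on $G$, are at most $k\gamma$. By (a) and (b), the pair
$$\Big(Z,\ G+\tfrac1{k\gamma}\{\varphi'=0\}\Big)$$
is lc near $G$. Thus $w(\varphi')\le k\gamma A_{Z,G}(w)$, which is the required inequality.

If $\hat u$ is trivial, then $\tau=0$, $w_0=0$ and $A_0=0$, and the center of $w$ dominates $\hat Y$. Over a suitable open subset of $\hat Y$, the variety $\hat X$ is smooth and $\varphi$ vanishes on no fiber. So $A_X(w)>0$, and Lemma 2.3 with (a) gives $w(\varphi)\le k\gamma A_X(w)$.

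In both cases $A_X(w)>0$, so $X$ is klt. ∎

**Lemma 2.6:** *The invariant $S_0$ of the filtration defined by $w_0$ on the spaces $H^0(X,-kK_X)$ is*
$$S_0=I\,\big(\theta(S_Y(u)+\sigma)+(1-\theta)\tau\big).$$

**Proof:** Let $k$ be divisible by $IJ$. The decomposition $\mathcal R_k=\bigoplus_\beta R_{k-|\beta|}z^\beta$ is compatible with $w_0$, and all degrees $j=k-|\beta|$ that occur are divisible by $J$. As $j\to\infty$, the dimension of $R_j$ is asymptotic to a constant times $j^m$, and the mean of $\hat u/j$ on $R_j$ tends to $S_Y(u)+\sigma$. The number of reduced monomials with $|\beta|\le l$ is asymptotic to a constant times $l^N$.

Therefore the distribution of $x=j/k$ on a basis of $\mathcal R_k$ converges to the probability measure on $[0,1]$ proportional to $x^m(1-x)^{N-1}dx$. Its mean is $\theta$. The factor $I$ comes from Lemma 1.5. ∎

**Proof of Theorem 2.1:** Let $\delta_*$ be the claimed value. The triple $(\operatorname{ord}_E,0,\mu)$ is admissible, so Lemmas 2.4(i) and 2.6 give $\delta(X)\le\delta_*$.

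For the reverse inequality, put
$$\kappa=\delta_*I\theta,\qquad c=\delta_*I(1-\theta)-J.$$
The definition of $\delta_*$ then reads $\kappa S+c\mu=A$. We have
$$\delta_*I\le\frac{A/\mu+J}{1-\theta},\qquad \theta<\frac{m+1}{N_0J},\qquad\gamma\le\frac2{JN},\qquad d\geq N.$$
So we may choose $N_0$, depending only on the stated data, such that
$$\kappa\le\min\{1,\delta(Y)\},\qquad \delta_*I\gamma\le1,\qquad \kappa\Lambda+\frac A{\mu d}\le1.\tag{2.7}$$
In particular $\kappa S\le A$, and hence $0\le c\le A/\mu$.

Let $(u,\sigma,\tau)$ be admissible. Then
$$A_0-\delta_*S_0=A_Y(u)-\kappa S_Y(u)+(1-\kappa)\sigma-c\tau\ \ge\ A_Y(u)-\kappa S_Y(u)-\frac cd\,u(f).$$
We have $A_Y(u)=A\,u(E)+A_{W,E}(u)$. Condition II gives $u(f)\le d\mu\,u(E)+A_{W,E}(u)$. Insert these and Lemma 2.2. The terms in $u(E)$ cancel, and (2.7) gives
$$A_0-\delta_*S_0\ \ge\ \Big(1-\kappa\Lambda-\frac cd\Big)A_{W,E}(u)\ \ge\ 0.$$

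Finally, let $w$ be any divisorial valuation on $X$. By Lemma 2.4(ii) and (1.2), we have $S_X(w)\le S_0+I\gamma(A_X(w)-A_0)$. Therefore
$$A_X(w)-\delta_*S_X(w)\ \ge\ (A_0-\delta_*S_0)+(1-\delta_*I\gamma)\big(A_X(w)-A_0\big)\ \ge\ 0.\qquad∎$$

## 3. Volumes on a Blow-up of a del Pezzo Surface of Degree Two

Let $C\subset\mathbb P^2$ be a smooth cubic. Choose $x_1,\dots,x_7\in C$ so that $\mathcal O_C(1),x_1,\dots,x_7$ are linearly independent over $\mathbb Z$ in $\operatorname{Pic}C$. Let $\Sigma$ be the blow-up of these points, with exceptional classes $e_1,\dots,e_7$. We identify $C$ with its strict transform, a member of $|H|$ for $H=-K_\Sigma$. A curve disjoint from $C$ would give a relation in $\operatorname{Pic}C$, so $\Sigma$ is a del Pezzo surface of degree two.

For $\nu\in\mathbb R^2$ put
$$\lambda=\nu_1(e_1-e_2)+\nu_2(e_3-e_4),\qquad s=\sqrt3\,|\nu|.$$
Then $\lambda\cdot H=0$ and $\lambda^2=-\frac23s^2$.

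Given $p\in C$, blow up $p$, and then twice more blow up the point of the strict transform of $C$ lying over $p$. Call the result $\widetilde\Sigma$, with exceptional curves $E_1,E_2,E_3$. Contracting $E_1$ and $E_2$ gives the weighted blow-up $\Sigma'\to\Sigma$ with weights $(1,3)$. Its exceptional curve $E'$ has log discrepancy $4$, and $(\Sigma',E')$ is plt. The divisor $3E'$ pulls back to $\mathcal E=E_1+2E_2+3E_3$, and $\mathcal E^2=-3$.

We suppress pull-backs from the notation. The strict transform of $C$ is $\widetilde C=H-\mathcal E=-K_{\widetilde\Sigma}$. Put $Q=H-\frac23\mathcal E$. Then
$$\widetilde C^2=-1,\qquad Q^2=\tfrac23,\qquad Q\cdot\widetilde C=Q\cdot E_1=Q\cdot E_2=0.$$
Call $p$ *independent* if $\mathcal O_C(1),x_1,\dots,x_7,p$ are linearly independent in $\operatorname{Pic}C$. All but countably many points of $C$ are independent.

**Lemma 3.1:** *(i) The class $yH+\lambda$ is ample on $\Sigma$ for $y>s$.*

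*(ii) The class $Q$ is nef for every $p$.*

*(iii) If $p$ is independent, then $yQ+\lambda$ is nef for $y\ge s$.*

**Proof:** (i) The $(-1)$-curves generate the cone of curves of $\Sigma$. Each has class $\frac12H+\lambda'$, with $\lambda'\cdot H=0$ and $\lambda'^2=-\frac32$. By the Cauchy-Schwarz inequality, $|\lambda\cdot\lambda'|\le s$.

(ii) We have $Q=\frac13H+\frac23\widetilde C$ and $Q\cdot\widetilde C=0$.

(iii) The class $P=yQ+\lambda$ has $P^2\ge0$ and $P\cdot H\ge0$. It is orthogonal to $\widetilde C$, $E_1$ and $E_2$. Let $\Gamma$ be any other irreducible curve, and put $l=\Gamma\cdot\widetilde C$.

If $l=0$, then $\mathcal O(\Gamma)$ is trivial on $\widetilde C$. Independence forces $\Gamma$ to be contracted to $p$, so $\Gamma$ is $E_1$ or $E_2$, which we excluded. Thus $l\ge1$. Adjunction gives $\Gamma^2\ge l-2$, and hence
$$(\Gamma+l\widetilde C)^2\ge l^2+l-2\ge0.$$
By the Hodge index theorem, $P\cdot\Gamma=P\cdot(\Gamma+l\widetilde C)\ge0$. ∎

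Assume from now on that $s<1$. We study the classes $D_t=H+\lambda-\frac t3\mathcal E$, which are the pull-backs of $H+\lambda-tE'$. Define the continuous function
$$V(\nu,t)=\begin{cases}2-\frac23s^2-\frac13t^2,&0\le t\le2,\\[2pt] \frac23\big((3-t)^2-s^2\big),&2\le t\le3-s,\\[2pt] 0,&t\ge3-s.\end{cases}$$

**Proposition 3.2:** *For every $p$ we have $\operatorname{vol}(D_t)\ge V(\nu,t)$, and $\operatorname{vol}(D_t)=0$ for $t\ge3$. If $p$ is independent, then $\operatorname{vol}(D_t)=V(\nu,t)$ for all $t\geq0$.*

**Proof:** We use the decompositions
$$D_t=\big(1-\tfrac t2\big)(H+\lambda)+\tfrac t2(Q+\lambda)\qquad(0\le t\le2),$$
$$D_t=\big((3-t)Q+\lambda\big)+(t-2)\widetilde C\qquad(2\le t\le3-s).$$
In the first range $V=D_t^2$. In the second, $V$ is the square of the first summand.

By Riemann-Roch, a class $P$ with $P^2\ge0$ and $P\cdot H\ge0$ has volume at least $P^2$. This gives the inequality. The vanishing for $t\ge3$ follows from Lemma 3.1(ii), since $Q\cdot D_t=2-\frac23t$.

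If $p$ is independent, Lemma 3.1 shows that $D_t$ is nef in the first range. It also shows that the second line is the Zariski decomposition. The volume vanishes at $t=3-s$, and hence for all larger $t$. ∎

We now produce points at which the inequality is strict. The Pell equation $l^2-3j^2=1$ has infinitely many solutions in positive integers. For each solution put
$$\rho=3jQ+l(e_1-e_2)=3jH-2j\mathcal E+l(e_1-e_2).$$
This is an integral class with $\rho^2=-2$ and $\rho\cdot\widetilde C=0$. Its restriction to $\widetilde C$ is trivial exactly when
$$6j\,p\sim3jH|_C+l(x_1-x_2).\tag{3.3}$$
Call $p$ *special* if (3.3) holds for some solution $(l,j)$. The points satisfying (3.3) form a coset of the $6j$-torsion subgroup of $C$. Since $j$ is unbounded, the special points are dense in the classical topology.

**Proposition 3.4:** *Let $p$ be special, and let $\nu=(r,0)$ with $0<r<1/\sqrt3$. Then $D_{3-s}$ is big.*

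**Proof:** Write $K=K_{\widetilde\Sigma}$, and consider the exact sequence
$$0\to\mathcal O(K+\rho)\to\mathcal O(\rho)\to\mathcal O_{\widetilde C}\to0.$$
Since $\rho\cdot H>0$, Serre duality gives $H^2(K+\rho)=H^2(\rho)=0$. Hence $h^1(\rho)\ge h^1(\mathcal O_{\widetilde C})=1$. As $\chi(\rho)=0$, the class $\rho$ is effective.

Put $s'=3jr/l$. The Pell equation gives $s'<\sqrt3\,r=s$. The class
$$D_{3-s'}=\frac rl\,\rho+(1-s')\widetilde C$$
is effective, and $D_0$ is big. So $D_t$ is big for $0\le t<3-s'$, and in particular for $t=3-s$. ∎

## 4. Independent versus Special Points on a Fano Fourfold

We turn the variation in $\nu$ into an invariant of a single Fano variety. Let $T$ be the complete toric surface whose rays are generated by $\pm(4,3)$ and $\pm(-3,4)$. Its anticanonical polygon is
$$\Pi=\{\nu:\ |4\nu_1+3\nu_2|\le1,\ \ |3\nu_1-4\nu_2|\le1\}.$$
This is a square centered at the origin, with side $2/5$. On $\Pi$ we have $s\le\sqrt6/5<1/2$.

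Let $Y\to\Sigma$ be the bundle with fiber $T$ associated with the line bundles $e_1-e_2$ and $e_3-e_4$. It is a fourfold with quotient singularities, and
$$H^0(Y,-kK_Y)=\bigoplus_{k\nu\in k\Pi\cap\mathbb Z^2}H^0\big(\Sigma,k(H+\lambda)\big).\tag{4.1}$$
For $p\in C$ put $W_p=Y\times_\Sigma\Sigma'$. Let $\pi:W_p\to Y$ be the projection, and let $E_p$ be the preimage of $E'$. Locally over $\Sigma'$, the pair $(W_p,E_p)$ is the product of $(\Sigma',E')$ with $T$. So Condition I holds, and $A_Y(E_p)=4$.

**Lemma 4.2:** *The variety $Y$ is Fano, and $-\pi^*K_Y-E_p$ is ample for every $p$.*

**Proof:** A torus-invariant divisor on a toric bundle is ample if it is ample on the fibers and on the torus-fixed sections. These sections correspond to the vertices $\nu$ of $\Pi$. On them, $-K_Y$ restricts to $H+\lambda$, which is ample by Lemma 3.1(i). The second divisor restricts to
$$H+\lambda-E'=\tfrac12(H-2E')+\big(\tfrac12H+\lambda\big).$$
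The first summand is nef by Lemma 3.1(ii), and it is positive on $E'$. The second is the pull-back of an ample class, because $s<1/2$. So the sum is ample on $\Sigma'$. ∎

**Proposition 4.3:** *Put $S_p=S_Y(E_p)$ and*
$$S_\infty=\frac{5950+7\sqrt6+3\sqrt3\,\log(1+\sqrt2)}{3650}.$$
*Then $S_\infty\le S_p\le3$ for all $p$. We have $S_p=S_\infty$ if $p$ is independent, and $S_p>S_\infty$ if $p$ is special. The number $S_\infty$ is transcendental and greater than $1$.*

**Proof:** The filtration by order of vanishing along $E_p$ respects (4.1). On each summand it is the filtration by order of vanishing along $E'$. Passing from sums to integrals, as in [Cu, KLM], we obtain
$$S_p=\frac{\int_\Pi\int_0^\infty\operatorname{vol}(D_t)\,dt\,d\nu}{\int_\Pi(H+\lambda)^2\,d\nu}.$$
Proposition 3.2 gives $S_p\le3$. It also bounds $S_p$ below by the same expression with $V$ in place of $\operatorname{vol}(D_t)$, with equality for independent $p$.

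If $p$ is special, Proposition 3.4 gives a point $(\nu,t)$, with $\nu$ interior to $\Pi$, at which $\operatorname{vol}(D_t)>0=V(\nu,t)$. Both functions are continuous, so the inequality between the integrals is strict.

It remains to evaluate the lower bound. We have $(H+\lambda)^2=2-2|\nu|^2$ and
$$\int_0^\infty V\,dt=\frac{10}3-2s^2+\frac49s^3=\frac{10}3-6|\nu|^2+\frac{4\sqrt3}3|\nu|^3.$$
The mean of $|\nu|^2$ over $\Pi$ is $2/75$. In polar coordinates, the mean of $|\nu|^3$ is
$$\frac1{125}\cdot\frac25\int_0^{\pi/4}\sec^5\phi\,d\phi=\frac{7\sqrt2+3\log(1+\sqrt2)}{2500}.$$
Substitution gives $S_\infty$. Transcendence follows from Lindemann's theorem, applied to $\log(1+\sqrt2)$. ∎

## 5. The Family of Kähler-Einstein Varieties

We apply Theorem 2.1 to the fourfold $Y$ and the divisors $E_p$, with $m=4$, $A=4$ and $\mu=1$.

The pairs $(W_p,E_p)$ form a family over $C$. It has a simultaneous log resolution, obtained by replacing $\Sigma'$ with $\widetilde\Sigma$ and $T$ with a toric resolution. Hence $\Lambda$ and $N_0$ can be chosen independently of $p$. We may assume $N_0\ge7$. By Lemma 4.2 there is a multiple $d_0$ of the Cartier index of $K_Y$ such that $d_0(-\pi^*K_Y-E_p)$ is a very ample Cartier divisor for all $p$.

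Let $n$ be large, and put $N=n-4$. Let $J$ be the largest multiple of $d_0$ with $N\ge N_0J$. Then $J\ge N/(2N_0)$.

Over a non-empty Zariski open subset of $C$, the spaces
$$H^0\big(W_p,\ d(-\pi^*K_Y-E_p)\big)\subset R_d$$
form a vector bundle. Choose a local section $f_p$ through a general element of one fiber. On the simultaneous resolution, the corresponding divisor in that fiber is smooth and transverse to the exceptional strata. This is an open condition in $p$. So $f_p$ satisfies Condition II for all $p$ in a non-empty Zariski open set $B\subset C$. Put
$$X_p=\operatorname{Proj}R[z]/(g-f_p),\qquad p\in B.$$

The graded rings are free over $R$ with a fixed basis, so this family is flat. The argument of Lemma 1.5, applied over $\hat Y\times B$, shows that the total space is normal and that its relative canonical sheaf is $\mathcal O(-I)$. Thus the family is $\mathbb Q$-Gorenstein. By Theorem 2.1, each $X_p$ is a Fano variety of dimension $n$, and
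$$\delta(X_p)=\frac{J+4}{(J+1)\big(1+\theta(S_p-1)\big)},\qquad\theta=\frac5{n+1}.\tag{5.1}$$
Let $\delta_\infty$ be the value of the right side when $S_p$ is replaced by $S_\infty$.

**Proof of Theorem A:** The right side of (5.1) is a strictly decreasing fractional linear function of $S_p$, with rational coefficients. So Proposition 4.3 shows that $\delta_\infty$ is transcendental and that $\delta(X_p)\le\delta_\infty$. Equality holds at independent points, and the inequality is strict at special points. This proves (2) and (3).

Since $S_\infty>1$, we have
$$\delta_\infty<1+\frac3{J+1}<1+\frac{12N_0}n.$$
Since $S_p\le3$ and $N_0\ge7$, we also have
$$\theta(S_p-1)<\frac{10}{N_0J}<\frac3{J+1}.$$
Hence $\delta(X_p)>1$. This proves (1), with $c_0=12N_0$.

Finally, by the semicontinuity theorem of [BL], the set $\{p\in B:\delta(X_p)\le c\}$ is Zariski closed for every $c$. For $c<\delta_\infty$ it misses the independent points, so it is finite. Every non-empty classical open subset of $B$ contains infinitely many special points. Their thresholds are less than $\delta_\infty$ and therefore converge to $\delta_\infty$. They thus contain a strictly increasing infinite sequence, which proves (4). ∎
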